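\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{conj}[prop]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\crit}{\sigma_{crit}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Rigidity of skeleta and the log canonical threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the complement of an anticanonical $\Q$-divisor with arbitrary singularities in a Fano manifold. Its skeleton is superheavy if the pair is log canonical, and otherwise becomes superheavy when thickened to Liouville radius $1-\lct$. On flag manifolds, in characteristic zero, no smaller radius suffices. In particular, the Entov--Polterovich quasi-state of $\CP^n$ computes the log canonical threshold of every homogeneous polynomial.
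\end{abstract}
\maketitle

\section{Introduction}

\subsection{Geometric setup}

Let $(M,J)$ be a Fano manifold of complex dimension $n$, and $\omega$ a K\"ahler form in the class $c_1(M)$. Take a non-zero section $s$ of $-NK_M$, and set
\[ \Delta=\tfrac1N\operatorname{div}(s),\qquad X=M\setminus\Delta. \]
We impose no condition on the singularities or multiplicities of $\Delta$.

Give $-K_M$ a Hermitian metric with curvature form $\omega$. Put $\varphi=-\frac1N\log|s|^2$ and $\theta=d^c\varphi$, where $d^cf=-\frac1{4\pi}df\circ J$. For a compact surface $u$ in $M$ with boundary in $X$, the Poincar\'e--Lelong formula reads
\begin{equation}\label{eq:PL}
\int_u\omega=\int_{\partial u}\theta+u\cdot\Delta .
\end{equation}
The Liouville field of $\theta$ is $Z=\nabla\varphi/4\pi$, and we write $Z^t$ for its flow. For $x\in X$, let $T(x)\in(0,\infty]$ be the time at which the forward flow of $x$ ceases to exist. Define $\rho=e^{-T}$ on $X$ and $\rho=1$ on $\Delta$. This function is continuous (Lemma~\ref{lem:rho}). The sets
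\[ K_\sigma=\{\rho\le\sigma\},\qquad 0\le\sigma\le1, \]
interpolate between the \emph{skeleton} $\mathbb L=K_0$ and $M$.

Choose a log resolution $\pi:\widetilde M\to M$ of $\Delta$, obtained by blowing up smooth centres over $\Delta$. Let $E_i$ be the components of $\pi^{-1}(\Delta)$, and write
\[ \pi^*\Delta=\sum_i m_iE_i,\qquad K_{\widetilde M}=\pi^*K_M+\sum_i(A_i-1)E_i. \]
The \emph{log canonical threshold} is $\lct(M,\Delta)=\min_iA_i/m_i$. The pair is \emph{log canonical} if this number is at least $1$. We set
\[ \crit=\max\{0,\,1-\lct(M,\Delta)\}. \]

Fix a coefficient field $\Bbbk$. Let $c(H)$ be the spectral invariant of the fundamental class, and $\zeta(H)=\lim_{k\to\infty}c(kH)/k$ the partial symplectic quasi-state of \cite{EP06}. Following \cite{EP09}, a compact set $K$ is \emph{heavy} if $\zeta(H)\ge\min_KH$ for all continuous $H$, and \emph{superheavy} if $\zeta(H)\le\max_KH$ for all continuous $H$. A superheavy set is not stably displaceable, and it meets every heavy set.

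\subsection{Rigidity results}

Borman, Sheridan and Varolgunes \cite{BSV} consider a simple crossings divisor $\Delta=\frac12\sum\lambda_iD_i$. Under their Hypothesis A, which says that $\lambda_i\le2$ for all $i$, they obtain a spectral sequence from the symplectic cohomology of $X$ to the quantum cohomology of $M$. They also show that the skeleton is \emph{$SH$-full}: every compact set in its complement has vanishing relative symplectic cohomology. When the hypothesis fails, the skeleton has to be thickened to radius $1-2/\max\lambda_i$.

This raises two questions. What replaces the hypothesis for a general divisor? And is the resulting radius the true one? For simple crossings, $2/\max\lambda_i$ is the log canonical threshold. We show that this invariant of birational geometry is the right replacement.

\begin{main}\label{thm:A}
For every $M$, $\Delta$ and $\Bbbk$, the set $K_{\crit}$ is superheavy. In particular, if $(M,\Delta)$ is log canonical, then $\mathbb L$ is superheavy.
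\end{main}

\begin{main}\label{thm:B}
Suppose that $M=G/P$ is a flag manifold and $\Bbbk$ has characteristic zero. Then $\{\rho\ge\crit\}$ is heavy. Consequently $\zeta(f\circ\rho)=f(\crit)$ for every continuous non-decreasing $f$, and in particular
\[ \zeta(\rho)=\max\{0,\,1-\lct(M,\Delta)\}. \]
\end{main}

\begin{maincor}\label{cor:C}
Let $\Bbbk=\Q$. For every $M$, the set $K_{\crit}$ is $SH$-full. If $M$ is a flag manifold, then
\[ K_\sigma\text{ is $SH$-full}\iff K_\sigma\text{ is superheavy}\iff\sigma\ge\crit. \]
Thus on a flag manifold the skeleton is $SH$-full exactly when the pair is log canonical.
\end{maincor}

A homogeneous polynomial $F$ of degree $d\ge1$ on $\C^{n+1}$ determines the divisor $\Delta=\frac{n+1}d\operatorname{div}(F)$ on $\CP^n$. We write $\lct_0(F)$ for the threshold of $F$ at the origin. It is the supremum of the $a$ for which $|F|^{-2a}$ is integrable near $0$.

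\begin{maincor}\label{cor:D}
Let $\Bbbk=\C$, and give $\CP^n$ the Fubini--Study form. For every $F$ we have
\[ \lct_0(F)=\frac{n+1}{d}\,\bigl(1-\zeta(\rho)\bigr), \]
and the level set $\{\rho=\crit\}$ is superheavy. If $F$ and $F'$ are irreducible, and a symplectomorphism of $\CP^n$ carries $\{F=0\}$ onto $\{F'=0\}$, then $\lct_0(F)=\lct_0(F')$.
\end{maincor}

\subsection{Earlier work}

For simple crossings divisors, the first statement of Corollary~\ref{cor:C} corresponds to \cite[Theorem D]{BSV}. Gathercole \cite{Ga} extended that result to a class of more singular divisors, by constructing contact hypersurfaces with controlled Reeb dynamics. Calabi--Yau and negatively monotone manifolds are treated in \cite{TV,Su}, and smooth divisors are studied further in \cite{Ka,JK}.

McLean \cite{Mc19} showed that the Floer cohomology of the monodromy of an \emph{isolated} hypersurface singularity determines its log canonical threshold. A conjectural relation between those Floer groups and contact loci in jet spaces appears in \cite{BBLN}. Our results allow non-isolated singularities, and they concern the spectral invariants of the closed manifold.

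\subsection{Outline of proofs}

\subsubsection{Theorem \ref{thm:A}}
The proof in \cite{BSV} uses commuting circle actions near the divisor, which are not available here. We use instead a complete K\"ahler metric of Poincar\'e type on $X$, as in \cite{CG}. In this metric the Reeb flow on a distant level set of the potential is slow, so its linearization is nearly parallel transport. The rotation of the linearized flow is then read off from the holonomy of the canonical bundle, which involves the numbers $m_i-A_i$. Gluing potentials by taking maxima, as in \cite{Mc20}, places this level set inside $(X,\omega)$.

We then push a step-shaped Hamiltonian outwards until its support lies in a stably displaceable neighbourhood of $\Delta$. The rotation estimate prevents a large spectral invariant from decreasing along the way. This is a spectral version of the contact Fukaya trick of \cite{TV,BSV}.

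\subsubsection{Theorem \ref{thm:B}}
Suppose $\ell=\lct(M,\Delta)<1$. We count thimbles having contact order at least $m$ with $\Delta$ at the origin. For normal crossings, counts of this kind appear in \cite{GP,To}. By a theorem of Musta\c t\u a, the contact condition has codimension at least $\ell m$. A sphere bubble of Chern number $b$ lowers the complex dimension by $b$, but it relaxes the condition by at most $\ell b$.

So the failure of log canonicity is exactly what excludes bubbling, and the count defines a Floer cycle $\Theta$. Its action is too low for its degree, unless $\zeta(\rho)\ge1-\ell$ or $[\Theta]=0$. On a flag manifold we show that $[\Theta]\ne0$, by moving the contact condition with the group of jets into $G$. No virtual techniques are needed.

\subsection{A conjecture}

We have not proved the lower bound for Fano manifolds which are not homogeneous.

\begin{conj}\label{conj}
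Theorem \ref{thm:B} holds for every Fano manifold.
\end{conj}

The cycle $\Theta$ and its action bound exist on every Fano manifold. What is missing is that $[\Theta]\neq0$ for infinitely many $m$.

\subsection{Examples}

\begin{example}
Suppose a hypersurface of degree $d$ in $\CP^n$ has multiplicity at most $d/(n+1)$ at every point. The pair is then log canonical, so the skeleton is superheavy over every field.
\end{example}

\begin{example}
Let $F$ be the discriminant of binary cubics, and give $\CP^3$ the $SU(2)$-invariant Fubini--Study form. Then $\Delta$ is a reduced quartic, and $\mathbb L$ is the Chiang Lagrangian. The only multiplicity is $1$, but the cuspidal edge gives $\lct=5/6$. Hence $\zeta(\rho)=1/6$ over $\C$, and $\mathbb L$ is not heavy over $\C$. Its Floer cohomology is non-zero in characteristic $5$ \cite{EL}.
\end{example}

\begin{example}
For a smooth conic in $\CP^2$ we have $\crit=1/3$. The skeleton $\mathbb{RP}^2$ is superheavy over $\Z/2$ (see \cite{BSV}). So Theorem~\ref{thm:B} needs its hypothesis on the characteristic.
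\end{example}

\begin{example}
Let $\delta_k$ be the infimum of $\lct(M,\Delta)$ over divisors of $k$-basis type. Then $M$ is K-semistable if and only if $\lim\delta_k\ge1$ \cite{FO,BJ}. In that case Theorem~\ref{thm:A} shows that the supremum of $\zeta(\rho)$ over these divisors tends to $0$ as $k\to\infty$. Conjecture~\ref{conj} would make this a characterization of K-semistability.
\end{example}

\subsection{Outline}
Section~\ref{s:spec} gives a criterion for superheaviness in terms of Reeb orbits, and Section~\ref{s:dom} constructs domains which satisfy it. Section~\ref{s:cyc} concerns the cycle $\Theta$. The main results are deduced in Section~\ref{s:pf}.

\section{Spectral invariants and Liouville subdomains}\label{s:spec}

\subsection{Floer theory conventions}

We use Hamiltonian Floer homology of the monotone manifold $M$ as in \cite{MS,EP09}. Our signs are $\omega(X_H,\cdot)=-dH$ and
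\[ \cA_H(x,w)=\int_0^1H_t(x(t))\,dt-\int_w\omega \]
for an orbit $x$ with cap $w$. Caps of equal area are identified. The degree $|x,w|$ equals the Morse index for constant orbits of small functions. Attaching a sphere of Chern number $b$ lowers the action by $b$ and the degree by $2b$.

A non-zero homogeneous class $a\in QH_*(M)$ has a spectral invariant $c(a;H)$, and $c(H)=c([M];H)$. We use the following facts from \cite{EP06,EP09}.
\begin{enumerate}
\item[(S1)] $c(a;H)$ is monotone and $1$-Lipschitz in $H$. For non-degenerate $H$ it is the action of a capped orbit of degree $|a|$.
\item[(S2)] $c(a;0)\le c(a;H)+c(\bar H)$, where $\bar H$ generates the inverse flow.
\item[(S3)] $\zeta$ is monotone, $1$-Lipschitz, positively homogeneous and invariant under symplectomorphisms. It commutes with adding constants, and it is subadditive on Poisson commuting functions.
\item[(S4)] If $H$ is smooth and has stably displaceable support, then $\zeta(H)\le0$. Indeed $H^{-1}(0)$ is a stable stem, and stable stems are superheavy \cite[Theorem 1.8]{EP09}.
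\end{enumerate}
We also use McLean's theorem that a compact subvariety of positive codimension in a K\"ahler manifold is stably displaceable \cite[Proposition 6.20 and its corollary]{Mc20}. It follows that $\Delta$ has a stably displaceable neighbourhood.

Let $\rot(x,w)$ be half the mean Conley--Zehnder index, with the sign for which the path $e^{2\pi iat}$ has $\rot=a$. It is the asymptotic winding number of the determinant of the unitary part of the linearized flow. It is continuous under perturbation, and
\[ \bigl|\,|x,w|-n+2\rot(x,w)\bigr|\le n \]
for non-degenerate orbits \cite{SZ}. The \emph{mixed action}
\[ \widetilde\cA(x)=\cA(x,w)+\rot(x,w) \]
does not depend on the cap; compare \cite{EP09} and the mixed index of \cite{BSV}. For a capped orbit of degree $2n$ we have $\widetilde\cA\ge\cA-n$.

For a loop in $X$ we can also measure rotation against the multivalued section $s^{1/N}$ of $\Lambda^n_\C TX$. We denote the result by $\rot_s$. Then $\rot(x,w)=\rot_s(x)+w\cdot\Delta$, so \eqref{eq:PL} gives
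\begin{equation}\label{eq:mixed}
\widetilde\cA(x)=\int_0^1H_t(x(t))\,dt-\int_x\theta+\rot_s(x).
\end{equation}

\begin{lem}\label{lem:mono}
Let $H_\tau$, $\tau\in[\tau_0,\tau_1]$, be a smooth family of Hamiltonians. Suppose that $\int\partial_\tau H_\tau\,dt\ge0$ along every one-periodic orbit of $H_\tau$ with $\widetilde\cA\ge1$, for every $\tau$. Then
\[ c(H_{\tau_0})\le\max\{n+1,\,c(H_{\tau_1})\}. \]
\end{lem}

\begin{proof}
Fix $\epsilon>0$. By the Arzel\`a--Ascoli theorem and the continuity of $\widetilde\cA$, every family $H'_\tau$ sufficiently $C^\infty$-close to $H_\tau$ satisfies the hypothesis with $0$ replaced by $-\epsilon$. Take a generic such family. It is non-degenerate for all but finitely many $\tau$.

On each of the remaining intervals there are finitely many capped orbits of degree $2n$. They vary smoothly, and the derivative of the action of each is $\int\partial_\tau H'_\tau\,dt$. By (S1), the Lipschitz function $c(H'_\tau)$ agrees at each point with one of these actions. Where $c(H'_\tau)>n+1$, any orbit realizing it has $\widetilde\cA\ge1$. So the derivative of $c(H'_\tau)$ is at least $-\epsilon$ almost everywhere on that set. Integrate, and let $\epsilon\to0$ and $H'\to H$.
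\end{proof}

\subsection{Liouville subdomains}

By a \emph{Liouville subdomain} we mean a compact domain $W\subset X$ with a Liouville form $\theta_W$, convex along $\partial W$, such that $\theta_W-\theta$ is exact. Let $Z_W$ be its Liouville field. Let $r:M\to[0,1]$ be its radial coordinate, which equals $e^t$ on $Z_W^t(\partial W)$, vanishes on the skeleton of $W$, and is $1$ outside $W$. Put $W_\sigma=\{r\le\sigma\}$ for $\sigma<1$.

\begin{lem}\label{lem:rho}
For large $R$, the set $P_R=\{\varphi\le R\}$ is a Liouville subdomain for $\theta$. Its radial coordinate converges uniformly to $\rho$ as $R\to\infty$.
\end{lem}

\begin{proof}
Let $f$ be a local holomorphic function representing $s$. The \L ojasiewicz inequality gives $|df|\ge|f|^{1-\epsilon}$ near its zero set, for some $\epsilon>0$. Hence $|d\varphi|\ge e^{\epsilon'\varphi}$ near $\Delta$, for some $\epsilon'>0$. So $\varphi$ has no critical points there. Since $Z\varphi=|d\varphi|^2/4\pi$, the supremum of $T$ on $\{\varphi\ge R\}$ tends to $0$ as $R\to\infty$.
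\end{proof}

It follows that $\rho$ is continuous, $\rho^{-1}(1)=\Delta$, and $\rho\circ Z^t=e^t\rho$. It also follows that $\zeta$ is subadditive on continuous functions of $\rho$, because these are uniform limits of smooth functions of the radial coordinate of $P_R$.

\begin{lem}\label{lem:scale}
Let $W$ be a Liouville subdomain and $0<\sigma<1$. Some Hamiltonian isotopy of $M$ carries $W_\sigma$ into $K_\sigma$.
\end{lem}

\begin{proof}
For $t\in[\sigma,1]$, consider the embedding $j_t=Z^{\log t}\circ Z_W^{-\log t}:W_\sigma\to X$. The form $j_t^*\theta-\theta_W$ is exact, so this isotopy of embeddings extends to a Hamiltonian isotopy of $M$. The map $j_1$ is the inclusion, and $j_\sigma(W_\sigma)=Z^{\log\sigma}(W)\subset K_\sigma$.
\end{proof}

Let $\gamma$ be a closed Reeb orbit on $\partial W$. We define $\rot_s(\gamma)$ using any Hamiltonian which has $\partial W$ as a regular level set and whose flow runs along $\gamma$ in the positive direction. The choice does not matter. The linearized flows of all such Hamiltonians preserve the characteristic line and $T\partial W$, and they induce the same flow on the quotient.

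\begin{prop}\label{prop:crit}
Let $W$ be a Liouville subdomain such that $\overline{M\setminus W}$ is stably displaceable. Let $0\le a<1$, and suppose that every closed Reeb orbit $\gamma$ on $\partial W$ satisfies
\[ \rot_s(\gamma)\le a\cdot\operatorname{period}(\gamma). \]
Then $W_\sigma$ is superheavy for every $\sigma\in(a,1)$.
\end{prop}

\begin{proof}
Choose $\sigma_1\in[\sigma,1)$ such that $\{r\ge\sigma_1\}$ is stably displaceable. Let $\eta\in(0,1)$ satisfy $(1+\eta)\sigma_1<1$. Let $\chi$ be a smooth non-decreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[1+\eta,\infty)$.

It suffices to prove that $\zeta(\chi(r/\sigma))\le0$ for all such $\chi$. Indeed, given a continuous $H$ and $\epsilon>0$, we have $H\le\max_{W_\sigma}H+\epsilon+C\chi(r/\sigma)$ for small $\eta$ and large $C$.

Put $b=2/(\sigma-a)$. For $k>0$, consider the family
\[ H_\tau=h_\tau(r)=k\,e^{b\tau}\chi(r/\tau),\qquad \tau\in[\sigma,\sigma_1]. \]
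We have $\partial_\tau H_\tau=bh_\tau-(r/\tau)h'_\tau$. This is non-negative at constant orbits, where $h_\tau'=0$.

A non-constant orbit lies on a level with $\sigma\le r\le2\tau$. It corresponds to a closed Reeb orbit of period $h'_\tau(r)$. By \eqref{eq:mixed}, its mixed action is at most
\[ h_\tau-(r-a)h'_\tau. \]
If the mixed action is positive, then $h'_\tau<h_\tau/(\sigma-a)$, and therefore $\partial_\tau H_\tau\ge0$.

Lemma~\ref{lem:mono} now gives $c(H_\sigma)\le\max\{n+1,c(H_{\sigma_1})\}$. The support of $H_{\sigma_1}$ is stably displaceable, so $c(H_{\sigma_1})\le o(k)$ by (S4). Divide by $k$ and let $k\to\infty$.
\end{proof}

\section{Special Liouville subdomains}\label{s:dom}

In this section we prove the following.

\begin{prop}\label{prop:dom}
For every small rational $\delta>0$ there is a Liouville subdomain $W$, containing $K_{1-3\delta}$ in its interior, such that every closed Reeb orbit on $\partial W$ satisfies
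\[ \rot_s(\gamma)\le\Bigl(\frac{\crit}{1-2\delta}+\delta\Bigr)\operatorname{period}(\gamma). \]
\end{prop}

\subsection{A metric of Poincar\'e type}

There is an effective $\pi$-exceptional divisor whose negative is $\pi$-ample. Subtracting a small multiple of it from $(1-\delta)\pi^*\Delta$, we obtain an ample $\Q$-divisor $\sum\kappa_iE_i$ with
\begin{equation}\label{eq:kappa}
(1-2\delta)m_i<\kappa_i<m_i.
\end{equation}
Let $s_i$ be a section defining $E_i$, and put $t_i=-\log|s_i|^2$. The forms $dd^ct_i$ extend smoothly to $\widetilde M$. We choose the Hermitian metrics so that $\omega'=\sum\kappa_i\,dd^ct_i$ is K\"ahler on $\widetilde M$. After scaling the $s_i$, we may assume that the $t_i$ are as large as we like everywhere.

Define functions and forms on $X$ by
\[ \psi=\sum_i(\kappa_it_i-\log t_i),\qquad
\omega_\psi=dd^c\psi=\Bigl(\omega'-\sum_i\frac{dd^ct_i}{t_i}\Bigr)+\sum_i\frac{dt_i\wedge d^ct_i}{t_i^2}. \]
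We may assume that the bracket lies between $\omega'/2$ and $2\omega'$, so that $\omega_\psi$ is K\"ahler. Let $\varphi_\psi=-\frac1N\log|s|^2_{\omega_\psi}$, where the norm on $\Lambda^n_\C TX$ is now induced by $\omega_\psi$.

\begin{lem}\label{lem:metric}
The following estimates hold uniformly on $X$, in the metric $\omega_\psi$.
\begin{enumerate}
\item[(a)] $|dt_i|=O(t_i)$ and $|\nabla^2t_i|=O(t_i)$.
\item[(b)] As $t_i\to\infty$, the ratio $|dt_i|/t_i$ stays bounded away from zero, and $\langle dt_i,dt_j\rangle=o(t_it_j)$ for $j\ne i$.
\item[(c)] $d\varphi_\psi=\sum_i(m_i-A_i)\,dt_i+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the usual quasi-coordinates for such metrics \cite{TY}. Cover $\widetilde M$ by finitely many charts, in which each $E_i$ that meets the chart is a coordinate hyperplane $z_i=0$. Then $t_i+\log|z_i|^2$ is smooth.

Fix $p\in X$. For each $i$ such that $T_i=t_i(p)$ exceeds a large fixed constant, replace $z_i$ by the coordinate $w_i$ given by
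\[ z_i=z_i(p)\,e^{T_iw_i},\qquad |w_i|<\tfrac14. \]
In every $C^k$ norm on the new chart, we have
\[ z_i=O(e^{-T_i/5}),\qquad t_i/T_i=1-2\operatorname{Re}w_i+O(1/T_i). \]
So smooth functions on $\widetilde M$ have uniformly bounded derivatives in these charts. The matrix of $\omega_\psi$ is uniformly positive and has uniformly bounded derivatives. This proves (a).

As $T_i\to\infty$, the same formulas show three things at $p$. The vector $\partial/\partial w_i$ becomes orthogonal to the other coordinate vectors. The covector $dt_i/t_i$ tends to $-2\,d\operatorname{Re}w_i$. Finally, $dt_j(\partial/\partial w_i)\to0$ for $j\ne i$. This proves (b).

As a meromorphic section of $-NK_{\widetilde M}$, the section $s$ has order $N(m_i-A_i+1)$ along $E_i$. Also $\partial/\partial w_i=T_iz_i\,\partial/\partial z_i$. So in the frame given by the new coordinates, $s$ is a constant times $\prod z_i^{N(m_i-A_i)}$ times a nowhere vanishing function on the original chart. Taking the logarithm of the norm gives (c).
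\end{proof}

\subsection{Rotation estimate}

\begin{lem}\label{lem:rot}
For large $R$, the set $Y_R=\{\psi=R\}$ is a regular level set. Every closed Reeb orbit of $d^c\psi$ on $Y_R$ satisfies the inequality of Proposition~\ref{prop:dom}.
\end{lem}

\begin{proof}
On $Y_R$, the largest $t_i$ is comparable to $R$. We have $\langle dt_i,dt_j\rangle=o(R^2)$ for $i\neq j$. This follows from (a) if $t_i,t_j\le\sqrt R$, and from (b) otherwise. Since $d\psi=\sum\kappa_i\,dt_i+O(1)$, we obtain
\[ |d\psi|\asymp R,\qquad|\nabla^2\psi|=O(R),\qquad\langle dt_i,d\psi\rangle=\kappa_i|dt_i|^2+o(R^2). \]
Hence the functions $\nu_i=\langle dt_i,d\psi\rangle/|d\psi|^2$ satisfy
\begin{equation}\label{eq:nu}
\nu_i\ge-o(1),\qquad\sum_i\kappa_i\nu_i=1+o(1).
\end{equation}

We compute $\rot_s$ with the Hamiltonian field $J\nabla\psi$. Along it, Reeb time passes at the rate
\[ d^c\psi(J\nabla\psi)=|d\psi|^2/4\pi\asymp R^2. \]
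In a parallel unitary frame, the linearized flow is generated by $J\nabla^2\psi$. Its winding in that frame is therefore $O(R)$ per unit time, which is $O(1/R)$ per unit of Reeb time.

The determinant of a parallel frame winds relative to $s^{1/N}$ at the rate $d^c\varphi_\psi(J\nabla\psi)$. Per unit of Reeb time, (c) shows that this equals
\[ \frac{\langle d\varphi_\psi,d\psi\rangle}{|d\psi|^2}=\sum_i(m_i-A_i)\nu_i+O(1/R). \]
By the definition of $\crit$ and \eqref{eq:kappa},
\[ m_i-A_i\le\crit\,m_i\le\frac{\crit}{1-2\delta}\,\kappa_i. \]
Now \eqref{eq:nu} bounds the total rotation per unit of Reeb time by $\crit/(1-2\delta)+o(1)$.
\end{proof}

\subsection{Construction of $W$}

\begin{proof}[Proof of Proposition \ref{prop:dom}]
We have $\varphi=\sum m_it_i+O(1)$. By \eqref{eq:kappa}, both $\psi-(1-2\delta)\varphi$ and $\varphi-\psi$ tend to $+\infty$ at infinity in $X$. We write $\widetilde\max$ for the regularized maximum, which preserves strict plurisubharmonicity \cite[I.5.18]{De}. We make the following choices in order.
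\begin{itemize}
\item Choose $P=P_{R_1}$ containing $K_{1-\delta}$.
\item Put $\varphi_1=\widetilde\max\{(1-2\delta)\varphi,\ \psi-C_1\}$, with $C_1$ so large that $\varphi_1=(1-2\delta)\varphi$ near $P$. Outside a compact set, $\varphi_1=\psi-C_1$.
\item Choose $R$ so large that Lemma~\ref{lem:rot} applies, $V=\{\psi\le R\}$ contains $P$, and $\varphi_1=\psi-C_1$ near $\partial V$.
\item Put $\varphi_2=\widetilde\max\{\varphi_1,\ \varphi-C_2\}$, with $C_2$ so large that $\varphi_2=\varphi_1$ near $V$. Outside a compact set, $\varphi_2=\varphi-C_2$.
\end{itemize}

For $v\in[0,1]$ let $\varphi^v=(1-v)\varphi_2+v\varphi$. The forms $\omega^v=dd^c\varphi^v$ are K\"ahler. The Moser vector field $\xi_v$, defined by
\[ \omega^v(\xi_v,\cdot)=-d^c(\varphi-\varphi_2), \]
is compactly supported in $X$. Its time-one map $\mu$ satisfies $\mu^*\omega=\omega^0$, and $\mu^*\theta-d^c\varphi_2$ is exact. So $W=\mu(V)$, with the form $\mu_*d^c\varphi_2$, is a Liouville subdomain.

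The isotopy stays in $X$, and $J$ is compatible with every $\omega^v$. Therefore $\mu$ preserves the homotopy class of the trivialization $s$, and hence preserves $\rot_s$. The rotation estimate for $\partial W$ follows from Lemma~\ref{lem:rot}.

On $P$ we have $\varphi^v=\tau_v\varphi$ with $\tau_v=1-2\delta+2\delta v$. Thus $\xi_v=-(2\delta/\tau_v)Z$ there. This field points into $P$, so $\mu|_P=Z^{\log(1-2\delta)}$. Hence $W$ contains $K_{(1-\delta)(1-2\delta)}$, whose interior contains $K_{1-3\delta}$.
\end{proof}

\section{Floer cycles from contact loci}\label{s:cyc}

Throughout this section we assume that
\[ \ell:=\lct(M,\Delta)<1. \]
Number the divisors so that $\ell=A_1/m_1$. Let $m$ be a positive integer multiple of $m_1$, and put $e=\ell m$, which is an integer. Until Section~\ref{ss:nonvan}, $M$ is any Fano manifold.

\subsection{Contact loci}

For a holomorphic germ $u:(\C,0)\to M$, set $\ord_0u^*\Delta=\frac1N\ord_0u^*s\in[0,\infty]$. Fix $p\ge Nm$, and let $J_pM$ be the smooth variety of $p$-jets of such germs. For $j\le m$, the condition $\ord_0u^*\Delta\ge j$ defines a closed algebraic subset $\cZ_j\subset J_pM$. For $j\le0$ it is the whole space.

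By \cite{Mu} and \cite[Section 2]{ELM},
\[ \codim\cZ_j=\min\Bigl\{\sum a_iA_i\ :\ a_i\in\Z_{\ge0},\ \sum a_im_i\ge j\Bigr\}, \]
where the minimum is over those tuples for which the $E_i$ with $a_i>0$ have a common point. In particular,
\begin{equation}\label{eq:codim}
\codim\cZ_j\ge\ell j\quad\text{for all }j,\qquad\codim\cZ_m=e.
\end{equation}
Only finitely many distinct sets $\cZ_j$ occur. We stratify each of them by smooth locally closed subvarieties. We write $\cZ_m^\circ$ for the union of the strata of $\cZ_m$ of codimension $e$.

\begin{lem}\label{lem:semi}
Let $u_\nu$ be holomorphic maps from a disc to $M$, converging modulo bubbling to $u$. Suppose the bubbles at $0$ have total Chern number $b$. If $\ord_0u_\nu^*\Delta\ge m$ for all $\nu$, then $\ord_0u^*\Delta\ge m-b$.
\end{lem}

\begin{proof}
We may assume that $u$ does not map into $\Delta$. Choose a closed disc $B$ about $0$ which contains no other bubbling point and no other point of $u^{-1}(\Delta)$. Then $u_\nu\to u$ smoothly on $\partial B$, and $\int_Bu_\nu^*\omega\to\int_Bu^*\omega+b$. By \eqref{eq:PL},
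\[ u_\nu|_B\cdot\Delta\ \longrightarrow\ u|_B\cdot\Delta+b=\ord_0u^*\Delta+b. \]
The left-hand side is at least $m$, by positivity of intersections.
\end{proof}

\subsection{The cycle $\Theta$}\label{ss:cycle}

Let $(H,J_t)$ be regular Floer data. On $\C$, with its cylindrical end, choose a domain-dependent compatible almost complex structure and a Hamiltonian-valued one-form. We require these to equal $(J,0)$ near the origin and $(J_t,H_t\,dt)$ on the end. This gives the thimble equation of \cite{PSS}. Its solutions with output $(x,w)$ have index $2n-|x,w|$. They are holomorphic near $0$, so they have a $p$-jet there.

For generic data, the spaces of solutions are regular, and the jet evaluation is transverse to all our strata. The argument is the usual one (compare \cite[Section 6]{CM}). The equation is holomorphic near $0$. So the linearized operator, restricted to sections vanishing to order $p+1$ at $0$, is a Cauchy--Riemann operator on $u^*TM\otimes\mathcal O(-(p+1)\cdot0)$. The Hamiltonian term can be varied freely over an open subset of the domain. By unique continuation, the universal linearization is surjective on this restricted space. Hence the jet evaluation from the universal moduli space is a submersion, and the Sard--Smale theorem applies.

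Let $\mathcal M(x,w)$ be the space of solutions with output $(x,w)$ whose jet lies in $\cZ_m^\circ$. It is a manifold of dimension $2n-2e-|x,w|$. We orient it using the complex co-orientation of $\cZ_m^\circ$.

\begin{prop}\label{prop:cycle}
The spaces $\mathcal M(x,w)$ of dimension at most $1$ are compact up to breaking of Floer trajectories. Hence
\[ \Theta=\sum_{|x,w|=2n-2e}\#\mathcal M(x,w)\cdot(x,w) \]
is a cycle in $CF_{2n-2e}(H)$.
\end{prop}

\begin{proof}
Take a Gromov--Floer limit, and discard all sphere bubbles. We compare the virtual dimension of the remaining broken solution with that of $\mathcal M(x,w)$.

Each bubble away from the origin lowers the dimension by at least $2$, by monotonicity. Suppose the bubbles at the origin have total Chern number $b>0$. They lower the index by $2b$. By Lemma~\ref{lem:semi}, the jet of the remaining thimble lies in $\cZ_{m-b}$. By \eqref{eq:codim}, the resulting change in dimension is at most
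\[ -2b+2\bigl(e-\ell(m-b)\bigr)=-2(1-\ell)b<0. \]
The actual change is an even integer, so it is at most $-2$.

If there is no bubble at the origin, the limiting jet lies in $\cZ_m$. If it lies outside $\cZ_m^\circ$, the dimension again drops by at least $2$.

In each of these cases the remaining solution has negative virtual dimension. Its components are regular, so it does not exist. The usual gluing theorem now gives $\partial\Theta=0$.
\end{proof}

\subsection{Action estimate}

Let $r$ be the radial coordinate of a subdomain $P_R$ from Lemma~\ref{lem:rho}. Fix $\eta>0$. Let $f$ be a smooth function on $[0,1]$, constant near the endpoints, with
\begin{equation}\label{eq:f}
0\le f'\le1,\qquad|f(t)-t|\le\eta.
\end{equation}
Put $H=-mf(r)$. Consider the thimble data $(J,\chi H\,dt)$, where $\chi$ is a radial cutoff on $\C$ which vanishes near the origin. Take a sequence of generic data converging smoothly to these. Denote their Hamiltonians by $H_\nu$ and the resulting cycles by $\Theta_\nu$.

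\begin{prop}\label{prop:action}
As $\nu\to\infty$, every generator occurring in $\Theta_\nu$ has action at most $-(1-\eta)m+o(1)$.
\end{prop}

\begin{proof}
Let $u_\nu$ be thimbles contributing to $\Theta_\nu$, with output actions $a_\nu$. We may assume $a_\nu\ge-m$, so that their energies are bounded. A subsequence converges on compact sets, modulo bubbling, to a finite-energy solution $u$ for the limiting data. Let $b\ge0$ be the total Chern number of the bubbles at the origin.

Let $B\subset\C$ be a large round disc with no bubbling point on its boundary. Write $\cA_H(u|_B)$ for the action of the loop $u|_{\partial B}$ with the cap $u|_B$. The action decreases along the cylindrical end, and bubbles have positive area. Therefore
\begin{equation}\label{eq:limsup}
\limsup_\nu a_\nu\le\cA_H(u|_B)-b.
\end{equation}
Since $u$ has finite energy, there is an exhausting sequence of such discs $B_k$ for which $u|_{\partial B_k}$ converges in $W^{1,2}$ to an orbit $x$ of $H$. Note that $u$ is holomorphic wherever its image lies outside $P_R$.

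Suppose first that $x$ lies in $P_R$. Then $u$ does not map into $\Delta$, so its intersections with $\Delta$ are isolated and positive. By Lemma~\ref{lem:semi}, $u|_{B_k}\cdot\Delta\ge m-b$. Along $x$ we have
\[ \int H\,dt-\int_x\theta=-m\bigl(f(r)-rf'(r)\bigr)\le\eta m, \]
by \eqref{eq:f}. So \eqref{eq:PL} gives $\limsup_k\cA_H(u|_{B_k})\le\eta m-m+b$. Together with \eqref{eq:limsup}, this proves the claim in this case.

Suppose now that $x$ lies outside $P_R$. Then $x$ is constant, and $H(x)=-mf(1)$. Let $g$ be a concave function with $g(t)=t$ for $t\le R$, which is constant for large $t$. Then $g(\varphi)$ is smooth on $M$. The form
\[ \omega-dd^cg(\varphi)=(1-g'(\varphi))\,\omega-g''(\varphi)\,d\varphi\wedge d^c\varphi \]
is semipositive and vanishes on $P_R$. Its pullback by $u$ is therefore non-negative. By Stokes' theorem,
\[ \int_{B_k}u^*\omega\ge\int_{\partial B_k}u^*d^cg(\varphi)\ \longrightarrow\ 0. \]
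Hence $\limsup_k\cA_H(u|_{B_k})\le-mf(1)\le-(1-\eta)m$. We conclude by \eqref{eq:limsup} again.
\end{proof}

\subsection{Non-vanishing on flag manifolds}\label{ss:nonvan}

\begin{prop}\label{prop:nonvan}
If $M=G/P$ and $\Bbbk$ has characteristic zero, then $[\Theta]\ne0$ for all generic data.
\end{prop}

\begin{proof}
We construct a count of spheres which is positive, and which factors through $[\Theta]$.

\emph{Step 1: a moduli problem on the sphere.} Fix $d$ with $k:=n+d-e\ge0$. Choose distinct points $z_1,\dots,z_k\in\CP^1\setminus\{0\}$ and smooth very ample divisors $D_1,\dots,D_k\subset M$. Choose also a holomorphic map $\gamma$ from a small disc about $0$ to $G$. Take perturbation data on $\CP^1$ which equal $(J,0)$ near $0$ and near each $z_j$. We consider solutions $u$ of Chern number $d$ such that
\begin{equation}\label{eq:constraints}
\text{the $p$-jet of $z\mapsto\gamma(z)^{-1}u(z)$ at $0$ lies in }\cZ_m^\circ,\qquad u(z_j)\in D_j\ \text{ for all }j.
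\end{equation}
This problem has virtual dimension $0$.

The proof of Proposition~\ref{prop:cycle} excludes bubbling, for generic data and in generic one-parameter families. At the origin, we apply Lemma~\ref{lem:semi} to $\gamma^{-1}u$. At $z_j$, a bubble may absorb the condition $u(z_j)\in D_j$, which has real codimension $2$. But every rational curve in $G/P$ has Chern number at least $2$, so the dimension still drops by at least $2$.

The group $J_pG$ of $p$-jets of maps to $G$ is connected. So the signed count $\mathcal N$ of solutions depends neither on the perturbation data nor on $\gamma$.

\emph{Step 2: positivity.} We compute $\mathcal N$ with the unperturbed equation. Since $TM$ is globally generated, all holomorphic spheres are regular. The group $J_pG$ acts transitively on $J_pM$. By Kleiman's theorem \cite{Kl}, a general $\gamma$ makes the jet evaluation transverse to all the translated strata, in every degree up to $d$. By Bertini's theorem, general $D_j$ make the other conditions transverse as well. So these data are regular. Everything is holomorphic, so every solution counts $+1$.

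It remains to arrange that there is a solution. Compose a very free rational curve with a self-map of $\CP^1$ of large degree. We obtain a sphere $u$ with
\[ H^1\bigl(\CP^1,u^*TM(-p-1)\bigr)=0. \]
Let $d$ be its Chern number. The jet evaluation on the space of spheres of Chern number $d$ is a submersion at $u$, so its image contains a dense open subset of $J_pM$. A general translate of $\cZ_m^\circ$ meets this subset. Hence the spheres satisfying the first condition in \eqref{eq:constraints} form a non-empty variety, of dimension $k$.

On any positive-dimensional irreducible variety of maps, evaluation at a general point $z$ is non-constant. A general very ample divisor therefore cuts out a non-empty hypersurface in it. Choosing general $z_1,D_1,z_2,D_2,\dots$ in turn, we reach a non-empty finite set. Thus $\mathcal N>0$.

\emph{Step 3: gluing.} Take $\gamma=1$. Insert a neck carrying the data $(H,J_t)$ along a small circle which separates $0$ from the $z_j$. As the neck becomes infinitely long, the sphere breaks into the thimble of Section~\ref{ss:cycle} and an opposite thimble carrying the points $z_j$.

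Count solutions on the opposite thimble which have input $(x,w)$, satisfy $u(z_j)\in D_j$, and close up with $w$ to a sphere of Chern number $d$. This defines a linear map
\[ \Xi:CF_{2n-2e}(H)\to\Bbbk. \]
Bubbling is excluded as in Step 1. So the one-dimensional moduli spaces show that $\Xi\circ\partial=0$. The cobordism parametrized by the length of the neck shows that $\Xi(\Theta)=\mathcal N$. This is non-zero in $\Bbbk$, so $\Theta$ is not a boundary.
\end{proof}

\section{Proofs}\label{s:pf}

\subsection{Proof of Theorem \ref{thm:A}}

Let $\crit<\sigma<1$. Choose $\delta$ so small that $\{\rho\ge1-3\delta\}$ is stably displaceable and
\[ \frac{\crit}{1-2\delta}+\delta<\sigma. \]
Let $W$ be given by Proposition~\ref{prop:dom}. By Proposition~\ref{prop:crit}, $W_\sigma$ is superheavy. By Lemma~\ref{lem:scale}, so is $K_\sigma$. Thus $\zeta(H)\le\max_{K_\sigma}H$ for every continuous $H$. Let $\sigma$ decrease to $\crit$. \qed

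\subsection{Proof of Theorem \ref{thm:B}}

If $\crit=0$, the set in question is $M$, which is heavy. So assume $\ell=\lct(M,\Delta)<1$. We first show that $\zeta(\rho)\ge1-\ell$.

Use the notation of Proposition~\ref{prop:action}. By Proposition~\ref{prop:nonvan}, $\Theta_\nu$ represents a non-zero class $a\in QH_{2n-2e}(M)$. This class is a combination of homology classes of $M$ capped by spheres of Chern number at most $e$. Hence $c(a;0)\ge-e$. By (S2) and Proposition~\ref{prop:action},
\[ c(\bar H_\nu)\ge-e+(1-\eta)m-o(1). \]
The Hamiltonians $\bar H_\nu$ converge uniformly to $mf(r)$. Therefore
\[ c(mf(r))\ge(1-\ell-\eta)\,m. \]
Letting $m\to\infty$ gives $\zeta(f(r))\ge1-\ell-\eta$. Now let $\eta\to0$ and $R\to\infty$. By Lemma~\ref{lem:rho}, we obtain $\zeta(\rho)\ge\crit$.

Next let $\sigma_1<\crit$. Let $\chi:[0,1]\to[0,1]$ be continuous and equal to $1$ on $[\sigma_1,1]$. Then
\[ \rho\le\sigma_1+(\crit-\sigma_1)\chi(\rho)+\max\{0,\rho-\crit\}. \]
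By Theorem~\ref{thm:A}, $\zeta$ vanishes on the last term. Subadditivity gives
\[ \crit\le\sigma_1+(\crit-\sigma_1)\,\zeta(\chi(\rho)), \]
so $\zeta(\chi(\rho))=1$.

Given a continuous $H$ and $\epsilon>0$, we can choose $\sigma_1$, $\chi$ and $C>0$ such that
\[ H\ge\min_{\{\rho\ge\crit\}}H-\epsilon+C\,(\chi(\rho)-1). \]
Applying $\zeta$ shows that $\{\rho\ge\crit\}$ is heavy. For non-decreasing $f$, this gives $\zeta(f\circ\rho)\ge f(\crit)$, and Theorem~\ref{thm:A} gives the opposite inequality. \qed

\subsection{Proof of Corollary \ref{cor:C}}

By \cite[Theorem 1.7]{MSV}, superheavy sets are $SH$-full, and heavy sets have non-zero relative symplectic cohomology. The first fact and Theorem~\ref{thm:A} deal with $\sigma\ge\crit$. If $M$ is a flag manifold and $\sigma<\crit$, then the heavy set of Theorem~\ref{thm:B} lies in the complement of $K_\sigma$. So $K_\sigma$ is not $SH$-full, and hence not superheavy. \qed

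\subsection{Proof of Corollary \ref{cor:D}}

Blowing up the origin of $\C^{n+1}$ shows that
\[ \lct_0(F)=\min\Bigl\{\frac{n+1}d,\ \lct(\CP^n,\operatorname{div}F)\Bigr\}=\frac{n+1}d\,(1-\crit). \]
The formula for $\lct_0(F)$ now follows from Theorem~\ref{thm:B}.

On $\CP^n$ the functional $\zeta$ is a genuine quasi-state \cite{EP06}. So $f\mapsto\zeta(f\circ\rho)$ is a probability measure on $[0,1]$. By Theorem~\ref{thm:B} it is the Dirac mass at $\crit$. Any continuous function bounded above by $0$ on $\{\rho=\crit\}$ is bounded above by $\epsilon+f\circ\rho$, for any $\epsilon>0$ and some $f$ with $f(\crit)=0$. So this level set is superheavy.

Finally, let $\phi$ be a symplectomorphism carrying $\{F=0\}$ onto $\{F'=0\}$, with $F$ and $F'$ irreducible. Primes denote the objects associated with $F'$. We have $H_1(X;\Z)=\Z/d$. Hence $d=d'$, and every closed one-form on $X'$ is exact.

Let $\crit<\sigma<1$, and put $W=P_R$. For large $R$ the set $W_\sigma$ contains $K_{\crit}$, so it is superheavy. Then $\phi(W)$ is a Liouville subdomain of $X'$, and $\phi(W_\sigma)$ is superheavy. By Lemma~\ref{lem:scale}, $K'_\sigma$ is superheavy. Theorem~\ref{thm:B} then gives $\sigma\ge\crit'$. Hence $\crit\ge\crit'$, and the opposite inequality follows by symmetry. \qed

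\end{document}
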